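\documentclass{article}
\usepackage{a4}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{mathrsfs}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\renewcommand{\S}{\mathscr S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\card}{\mathrm{card}\,}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}

\title{The Bruhat order of a spherical system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Borel subgroup has finitely many orbits in a spherical homogeneous space $G/H$. We classify these orbits, and determine their closure order, in terms of the spherical system, for every semisimple $G$ and every spherically closed $H$. The orbits are certain nodes of a finite oriented graph, built from a polytope and from the Weyl group, and inclusions of closures correspond to paths in the graph. The first step holds for all spherical subgroups: in a smooth projective toroidal embedding, the closure of a Borel orbit of $G/H$ is a union of Bia\l ynicki-Birula cells.
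\end{abstract}

\section*{Introduction}

Let $G$ be a complex semisimple group, $B$ a Borel subgroup and $H$ a spherical subgroup. The $B$-orbits in $G/H$ are finite in number (\cite{Bri86,Vi86}). Inclusion of closures defines a partial order on them, called the Bruhat order. For $H=B$ it is the Bruhat order of the Weyl group.

The Luna conjecture is now a theorem: wonderful varieties are classified by spherical systems (\cite{Lu01,Lo09a,BP16,CF09}). The combinatorial structure of the latter is described in \cite{Bra13}. Therefore the spherical system determines the ordered set of $B$-orbits, and one would like to know how.

The answer is known for some classes. Orbits and order have been described for symmetric spaces (\cite{RS90}), for the product of a maximal torus with the derived group of a maximal unipotent subgroup (\cite{Ti94}), and for wonderful compactifications of groups (\cite{Sp02}). The orbits have also been parametrized for spaces of minimal rank (\cite{Re10}) and for strongly solvable subgroups (\cite{GP18}).

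In general one has the weak order, given by the minimal parabolic subgroups, and Knop's action of the Weyl group (\cite{Kn95,Bri01,Re05}). However, an orbit which is minimal in the weak order need not be closed, so the induction used for symmetric spaces has no starting point. To our knowledge, no general description of the orbits by Luna's invariants, and no general description of their order, was available.

Here we give both for all spherically closed subgroups, the class to which Luna's theory reduces the classification of spherical subgroups. To a spherical system we attach a finite oriented graph. Its nodes come from the vertices of a polytope defined by the Cartan pairing, and its edges are of three kinds. \emph{The $B$-orbits correspond to the nodes which satisfy a positivity condition, and an orbit lies in the closure of another if and only if there is a path from the second node to the first} (Theorem~\ref{thm:main}). Dimensions, weight lattices and the weak order can be read on the graph as well.

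The proof rests on a geometric result which holds for every spherical subgroup (Theorem~\ref{thm:cells}). In a smooth projective toroidal embedding, the closure of a $B$-orbit of $G/H$ is a union of Bia\l ynicki-Birula cells, and the Bruhat order is given by chains of curves stable under a maximal torus.

\bigskip
Several ingredients are due to others. The relation between cells and $B$-orbits was found by Brion and Luna (\cite{BL87}). The properness of intersections with the boundary, and the list of the fixed loci of subtori of codimension 1, are due to Brion (\cite{Bri98,Bri97}). Cell decompositions of $B$-orbit closures were known for group compactifications (\cite{BPo00}). The use of invariant curves follows the case of Schubert varieties (\cite{Ca94}).

Two limits should be stated. For subgroups which are not spherically closed we prove the geometric description, but we do not in general write down the graph from the combinatorial invariants. Moreover, at vertices lying on a wall of the Weyl chamber our rule uses the known classification of smooth affine spherical varieties (\cite{KVS06,Lo09b}). This classification is not needed if $H$ lies in a Borel subgroup, or if $G$ is simply laced and no spherical root is twice a simple root.

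\bigskip
In Section~\ref{sec:def} we define the graph of a spherical system.

In Section~\ref{sec:cla} we state the classification of Borel orbits, with its simplified form and an example.

In Section~\ref{sec:cells} we prove the geometric description of the Bruhat order.

In Section~\ref{sec:graph} we compute the fixed points and the invariant curves of a wonderful variety, and complete the proofs.

\section{Basic Definitions}\label{sec:def}

\subsection{Spherical systems}

Let $G$ be semisimple and simply connected, and let $T\subset B$ be a maximal torus. Let $\Phi\supset\Phi^+\supset S$ be the sets of roots, positive roots and simple roots, and let $W$ be the Weyl group.

Let $\S=(S^p,\Sigma,A)$ be a spherical system of adjoint type. We keep the terminology of \cite{Bra13}: $\Delta$ is the set of colors, $\Delta(\alpha)$ is the set of colors attached to $\alpha\in S$ (empty if $\alpha\in S^p$), and $c\colon\Z\Delta\times\Z\Sigma\to\Z$ is the Cartan pairing.

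For $D\in\Delta$ let $\omega_D$ be the sum of the fundamental weights of the simple roots $\alpha$ such that $D\in\Delta(\alpha)$. This sum is doubled if $2\alpha\in\Sigma$. One has $\sigma=\sum_Dc(D,\sigma)\omega_D$ for all $\sigma\in\Sigma$.

\begin{definition}
The system $\S$ is called spherically closed if $\Sigma$ contains neither a root of type $b(n)$, $n\geq2$, whose short simple root lies in $S^p$, nor the root $2\alpha_1+\alpha_2$ of type $\mathsf G_2$.
\end{definition}

These are the systems of the spherically closed subgroups (\cite{Lu01}). Every spherical subgroup is normal in its spherical closure, with diagonalizable quotient. From now on $\S$ is spherically closed and $H$ is the corresponding subgroup.

\subsection{The polytope}

Choose positive integers $n_D$, $D\in\Delta$. For $a=(a_\sigma)\in\mathbb R^\Sigma$ set
\[n_D(a)=n_D-\sum_{\sigma\in\Sigma}a_\sigma\,c(D,\sigma),\qquad \mu(a)=\sum_{D\in\Delta}n_D(a)\,\omega_D .\]
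Notice that $\mu(a)=\mu(0)-\sum a_\sigma\sigma$, so $\mu$ is injective.

\begin{definition}
The polytope of $\S$ is
\[P=\{a\in\mathbb R^\Sigma:\ a_\sigma\geq0\ \ \forall\sigma\in\Sigma,\quad n_D(a)\geq0\ \ \forall D\in\Delta\}.\]
\end{definition}

It is bounded, since $\mu(P)$ consists of dominant weights. We fix the $n_D$ generic, in the following sense: \emph{at every point of $P$, those functions $a_\sigma$, $n_D(a)$ which vanish have linearly independent linear parts.} This holds if $(n_D)$ avoids finitely many hyperplanes. In particular $P$ is a simple polytope.

Let $F$ be a face of $P$. Let $\Sigma_F\subset\Sigma$ and $\Delta_F\subset\Delta$ index the functions $a_\sigma$ and $n_D(a)$ which vanish on $F$. Let $\Phi_F$ be the set of roots orthogonal to $\mu(F)$; its simple roots are the $\alpha\in S$ with $\Delta(\alpha)\subset\Delta_F$. Let $Q_F\supset B$ be the corresponding parabolic subgroup, with unipotent radical $Q_F^u$ and Levi subgroup $L_F\supset T$. Set
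\[\Gamma_F=\Big\{\gamma=\sum\gamma_\sigma\sigma\in\Z\Sigma:\ c(D,\gamma)\geq0\ \ \forall D\in\Delta_F,\quad\gamma_\sigma\leq0\ \ \forall\sigma\in\Sigma_F\Big\}.\]

\begin{definition}
Let $v$ be a vertex and $\sigma\in\Sigma_v$. Let $\tau_{v,\sigma}$ be the unique element of $\Q\Sigma$ which has pairing $0$ with all colors in $\Delta_v$, coefficient $1$ at $\sigma$, and coefficient $0$ at the other elements of $\Sigma_v$. The $\tau_{v,\sigma}$ are called the normal weights of $v$, and their set is denoted by $N_v$.
\end{definition}

The normal weights are linearly independent and orthogonal to $\Phi_v$.

\subsection{Nodes}

\begin{definition}
A model at the vertex $v$ is a pair $(K,V)$, where $K$ is a reductive group with $T\subset K\subset L_v$ and $V$ is a $K$-module, such that $L_v\times^KV$ is a spherical $L_v$-variety with weight monoid $\Gamma_v$.
\end{definition}

A smooth affine spherical variety is determined by its weight monoid (\cite{Lo09b}). These varieties are listed in \cite{KVS06}, see also \cite{PVS19}. Thus $v$ has either no model or essentially one, up to conjugation by the Weyl group of $L_v$. If $\mu(v)$ is regular then $K=T$, and the weights of $V$ are the opposites of the generators of $\Gamma_v$.

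Let $R(K,V)$ be the list of the $T$-weights of
\[\mathrm{Lie}\,Q_v^u\ \oplus\ (\mathrm{Lie}\,L_v/\mathrm{Lie}\,K)\ \oplus\ V\]
from which each element of $N_v$ is removed once. We will see in Lemma~\ref{lem:fixed} that this makes sense and that $R(K,V)$ is a subset of $\Phi$.

\begin{definition}
A node of $\S$ is a triple
\[x=(p,R,N)=\big(w\mu(v),\ wR(K,V),\ wN_v\big),\]
where $w\in W$, $v$ is a vertex and $(K,V)$ is a model at $v$. We call $p$ the position of $x$ and $N$ its set of normal weights.
\end{definition}

The group $W$ acts on the finite set of nodes. Notice that $N$ depends only on $p$.

Fix a one-parameter subgroup $\lambda$ of $T$ which is positive on $\Phi^+$ and non-zero on all normal weights of all nodes.

\begin{definition}
A node $(p,R,N)$ is called positive if $\langle\lambda,\tau\rangle>0$ for all $\tau\in N$.
\end{definition}

\subsection{Edges}

Let $\tau$ be a non-zero weight. Two subsets of $\Phi$ are called congruent modulo $\tau$ if they have the same number of elements in every non-zero class modulo $\Q\tau$. We say that a position $p'$ follows $p$ in the direction $\tau$ if $p'\in p+\Q_{>0}\tau$ and no node has its position strictly between $p$ and $p'$.

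\begin{definition}\label{def:graph}
The graph of $\S$ has the above nodes and the following edges. Here $x=(p,R,N)$ and $x'=(p',R',N')$ are nodes and $\beta\in\Phi$.
\begin{itemize}
\item[(E1)] If $\beta\in R$ and $-\beta\notin R$, then $x$ is joined to $s_\beta x$.
\item[(E2)] Assume that $\pm\beta\in R$ and $\langle\beta^\vee,p\rangle\geq0$, and that
\begin{itemize}
\item[-] $p'$ follows $p$ in the direction $\beta$,
\item[-] $R'$ is congruent to $R$ modulo $\beta$, $\beta\in R'$ and $-\beta\notin R'$,
\item[-] $\gamma\in R'$ and $\gamma+\beta\in\Phi$ imply $\gamma+\beta\in R'$.
\end{itemize}
Then $x$ is joined to $x'$ and to $s_\beta x'$.
\item[(E3)] Assume that $\tau\in N$, $-\tau\in N'$, $p'$ follows $p$ in the direction $-\tau$, and $R'$ is congruent to $R$ modulo $\tau$. Then $x$ is joined to $x'$.
\end{itemize}
Every edge is oriented so that $\langle\lambda,p\rangle$ decreases.
\end{definition}

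In (E2) the set $R'$ is obtained from $R$ by pushing its elements to the top of each $\beta$-string. We write $\mathcal F(x)$ for the set of nodes which can be reached from $x$ by an oriented path, including $x$ itself.

\section{Classification of Borel orbits}\label{sec:cla}

\subsection{The general rule}

\begin{theorem}\label{thm:main}
There is a bijection $x\mapsto O_x$ from the positive nodes of $\S$ to the $B$-orbits of $G/H$ with the following properties.
\begin{enumerate}
\item One has $O_{x'}\subset\overline{O_x}$ if and only if $x'\in\mathcal F(x)$.
\item If $x=(p,R,N)$, then $\dim O_x=\card(R\cap\Phi^+)+\card N$. The weights of the $B$-eigenfunctions on $O_x$ form the lattice $\Z N$.
\item Let $P_\alpha\supset B$ be the minimal parabolic subgroup of $\alpha\in S$. The open $B$-orbit of $P_\alpha O_x$ corresponds to the unique node of $\mathcal F(x)\cup s_\alpha\mathcal F(x)$ at which $\langle\lambda,p\rangle$ is maximal.
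\end{enumerate}
\end{theorem}

The proof is completed in \ref{subsec:end}. Notice that a path between two positive nodes may go through nodes which are not positive.

\begin{remark}
A connected group of $G$-automorphisms stabilizes every $B$-orbit, and so does the center of $G$. Hence the theorem also applies to a spherical subgroup $H_1$ whose spherical closure $H$ is generated by $H_1$, by $H^\circ$ and by the center.
\end{remark}

\subsection{Systems of Levi type}

\begin{definition}
The system $\S$ is said to be of Levi type if $K=L_v$ for every model $(K,V)$ at every vertex $v$.
\end{definition}

In this case the graph can be drawn using only the Cartan pairing and linear inequalities.

\begin{proposition}\label{prop:levi}\
\begin{enumerate}
\item The system $\S$ is of Levi type if $H$ lies in a Borel subgroup, or if $\Phi$ is simply laced and $\Sigma\cap2S=\emptyset$.
\item Let $\S$ be of Levi type. A vertex $v$ has a model if and only if no non-zero element of $\Gamma_v$ is a non-negative combination of spherical roots with support in $\Phi_v$. A node is determined by its position.
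\item Let $\S$ be of Levi type. For every position $p$ and every normal weight $\tau$ of $p$ there is a position $p'$ which follows $p$ in the direction $-\tau$. The edges are obtained as follows.
\begin{itemize}
\item[-] Join $p$ to $p'$.
\item[-] If $p'$ has fewer normal weights than $p$, then $\tau$ is a multiple of a root $\beta$. Join $p$ to $s_\beta p'$ too, and call $\pm\beta$ singular for $p'$ and for $s_\beta p'$.
\item[-] Finally, join every position $q$ to $s_\beta q$ whenever $s_\beta q\neq q$ and $\beta$ is not singular for $q$.
\end{itemize}
\end{enumerate}
\end{proposition}

\begin{example}
Let $G=\SL_3$ and $\Sigma=S=\{\alpha,\beta\}$, and consider the 2-comb. Its colors $D_0,D_1,D_2$ take on $(\alpha,\beta)$ the values $(1,1)$, $(1,-2)$, $(-2,1)$. If $n_{D_0}$ is smaller than $n_{D_1}$ and $n_{D_2}$, then $\mu(P)$ is a triangle with regular vertices
\[o,\qquad a=o-n_{D_0}\alpha,\qquad b=o-n_{D_0}\beta .\]
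Their sets of normal weights are $\{\alpha,\beta\}$, $\{\beta-\alpha\}$ and $\{\alpha-\beta\}$. There are 18 nodes. The positive ones are $o$ and, for each $w\in W$, exactly one of $wa$, $wb$. So there are 7 orbits.

Take $\langle\lambda,\alpha\rangle>\langle\lambda,\beta\rangle$. Then $O_b$ is the color $D_0$, which is minimal in the weak order but is not closed. The paths
\[b\to a\to s_\alpha o\to s_\alpha s_\beta b,\qquad\qquad b\to s_\beta o\to s_\beta s_\alpha a\]
show that its closure contains both orbits of codimension 2. None of the intermediate nodes is positive.
\end{example}

\section{Orbit closures and cells}\label{sec:cells}

In this section $G$ is any connected reductive group, $H$ is any spherical subgroup, and $X$ is a smooth projective toroidal embedding of $G/H$. Toroidal means that no color contains a $G$-orbit. Such embeddings always exist (\cite{Kn91}).

\subsection{Cells}\label{subsec:cells}

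The boundary of $X$ is a divisor with strict normal crossings. The $G$-orbits are its strata, and the stabilizer of a point has a dense orbit in the normal space to its stratum (\cite{BB96}). The set $X^T$ is finite, and the $T$-fixed points of a $G$-orbit form at most one $W$-orbit.

For $z\in X^T$, let $R(z)$ be the set of roots whose root subgroup moves $z$. Let $N(z)$ be the set of weights of the normal lines to the boundary divisors through $z$. The weights of $T_zX$ are the elements of $R(z)$ and those of $N(z)$, and the latter are linearly independent.

Let $\lambda$ be a one-parameter subgroup of $T$, positive on $\Phi^+$ and non-zero on all these weights. Set
\[C(z)=\{x\in X:\lim_{t\to0}\lambda(t)x=z\},\qquad C^-(z)=\{x\in X:\lim_{t\to\infty}\lambda(t)x=z\}.\]
These are affine spaces. They are tangent at $z$ to the parts of $T_zX$ where $\lambda$ is positive and negative, respectively. The cells $C(z)$ are $B$-stable and form a partition of $X$.

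By \cite{BL87}, the intersection of a cell with a $G$-orbit is either empty or a single $B$-orbit. A cell $C(z)$ meets $G/H$ if and only if $\lambda$ is positive on $N(z)$. Therefore the $B$-orbits $O$ of $G/H$ correspond to the fixed points $z_O$ with this property, and $O$ is open in $C(z_O)$.

An irreducible $T$-stable curve in $X$ contains exactly two fixed points $z$ and $z'$, where the general point of the curve lies in $C(z)\cap C^-(z')$. We say that the curve descends from $z$ to $z'$. Since $X$ is projective, there are no cycles of descending curves.

\begin{theorem}\label{thm:cells}
Let $O$ be a $B$-orbit of $G/H$, and let $Y$ be its closure in $X$.
\begin{enumerate}
\item The variety $Y$ is the union of the cells $C(z)$, $z\in Y^T$.
\item The set $Y^T$ consists of the points which can be reached from $z_O$ by a chain of descending curves.
\item A $B$-orbit $O'$ of $G/H$ lies in $Y$ if and only if $z_{O'}$ can be reached from $z_O$ by such a chain.
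\end{enumerate}
\end{theorem}

\subsection{Two dimension estimates}

The first lemma is due to Brion (\cite{Bri98}). We recall its proof.

\begin{lemma}\label{lem:proper}
If $X'\subset X$ is an irreducible closed $G$-stable subvariety, then $\dim(Y\cap X')\leq\dim Y-\mathrm{codim}\,X'$.
\end{lemma}

\begin{proof}
Let $Y'$ be an irreducible component of $Y\cap X'$, and set $k=\dim GY'-\dim Y'$. There are minimal parabolic subgroups $P_1,\ldots,P_k$ such that $P_k\cdots P_1Y'=GY'$. The closed irreducible $B$-stable set $P_k\cdots P_1Y$ meets $G/H$ and contains a $G$-orbit. As $X$ is toroidal, it is equal to $X$. Hence $\mathrm{codim}\,Y\leq k\leq\dim X'-\dim Y'$.
\end{proof}

The second lemma is a general property of isolated fixed points.

\begin{lemma}\label{lem:krull}
If $z\in Y^T$, then $\dim Y\leq\dim(Y\cap C(z))+\dim(Y\cap C^-(z))$.
\end{lemma}

\begin{proof}
Let $\Omega$ be an affine $T$-stable neighborhood of $z$ in $Y$ with no other fixed point. The sets $Y\cap C(z)$ and $Y\cap C^-(z)$ are closed cones in $\Omega$; let $d_+$ and $d_-$ be their dimensions. Choose a system of parameters on each of them, homogeneous for $\lambda$. Lift these $d_++d_-$ functions to homogeneous functions on $\Omega$.

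Let $Y_1$ be an irreducible component through $z$ of their common zero set. It is stable under $\lambda$, and it meets $C(z)\cup C^-(z)$ only in $z$. This means that the fiber through $z$ of the quotient $Y_1\to Y_1/\!/\C^*$ is a point. If $Y_1$ had positive dimension, $\C^*$ would act non-trivially on it and all fibers would have positive dimension. So $Y_1=\{z\}$, and the claim follows from Krull's theorem.
\end{proof}

\subsection{The Bruhat order}

\begin{proof}[Proof of Theorem~\ref{thm:cells}]
Let $z\in Y^T$. Consider the boundary divisors through $z$ whose normal weight is positive on $\lambda$. Let $r$ be their number, and let $X'$ be the component through $z$ of their intersection. Then $C^-(z)\subset X'$.

Let $U'$ be the product, in some order, of the root subgroups of the positive roots in $R(z)$. One has $\dim C(z)=\dim U'+r$. The action map
\[U'\times C^-(z)\to X'\]
is \'etale at $(1,z)$, as one sees on tangent spaces, and it sends $U'\times(Y\cap C^-(z))$ into $Y\cap X'$. Every component of $Y\cap C^-(z)$ passes through $z$. Thus Lemma~\ref{lem:proper} gives $\dim U'+\dim(Y\cap C^-(z))\leq\dim Y-r$, that is,
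\[\dim(Y\cap C^-(z))\leq\dim Y-\dim C(z).\]
By Lemma~\ref{lem:krull} we get $\dim(Y\cap C(z))\geq\dim C(z)$. Hence $C(z)\subset Y$, and moreover
\begin{equation}\label{eq:slice}
\dim(Y\cap C^-(z))=\dim Y-\dim C(z).
\end{equation}
If a cell meets $Y$, then its fixed point lies in $Y$. This proves (1).

A curve which descends from $z\in Y^T$ lies in $\overline{C(z)}$, hence in $Y$. So all the points reached from $z_O$ are in $Y^T$.

Conversely, let $z\in Y^T$, $z\neq z_O$. Then $\dim C(z)<\dim Y$, so the cone $Y\cap C^-(z)$ has positive dimension by \eqref{eq:slice}. By Borel's fixed point theorem, applied to its projectivization, it contains a $T$-stable curve. This curve descends to $z$ from another point of $Y^T$. Since there are no cycles, repeating the argument leads to $z_O$. This proves (2).

Finally, $O'$ is dense in $C(z_{O'})$, so (3) follows from (1) and (2).
\end{proof}

In particular $Y$ is paved by affine spaces, and has no cohomology in odd degrees. Applied to the closures of the $G$-orbits of $X$, the theorem gives the closures of all the $B$-orbits of $X$.

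\begin{corollary}\label{cor:weak}
Let $\alpha\in S$ and let $O'$ be the open $B$-orbit of $P_\alpha O$. Then $z_{O'}$ lies in $Y^T\cup s_\alpha Y^T$, and every point of this set can be reached from $z_{O'}$ by descending curves.
\end{corollary}

\begin{proof}
The closure of $O'$ is $P_\alpha Y$, which contains $Y\cup s_\alpha Y$. A general point of it has the form $uy$, with $u$ in the root subgroup of $\alpha$ and $y\in s_\alpha Y$. Hence $z_{O'}=\lim_{t\to0}\lambda(t)uy=\lim_{t\to0}\lambda(t)y$ lies in $s_\alpha Y$. Now apply Theorem~\ref{thm:cells} to $O'$.
\end{proof}

\section{The graph of a wonderful variety}\label{sec:graph}

Let now $X$ be the wonderful variety of $\S$, with boundary divisors $X_\sigma$, $\sigma\in\Sigma$. It is smooth, projective and toroidal. We prove that the graph of $\S$ records its $T$-fixed points and its $T$-stable curves.

\subsection{Local structure}

The colors form a basis of $\mathrm{Pic}\,X$, and the canonical section of $D$ is a $B$-eigenvector of weight $\omega_D$. The $B$-eigenfunction of weight $\gamma=\sum\gamma_\sigma\sigma$ has divisor $\sum_D c(D,\gamma)D-\sum_\sigma\gamma_\sigma X_\sigma$. The line bundle $\mathcal L$ of the divisor $\sum n_DD$ is ample (\cite{Bri89,Lu01}).

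So the $B$-eigensections of the powers of $\mathcal L$ correspond, up to scalars and powers, to the rational points $a$ of $P$. The section $s_a$ has weight proportional to $\mu(a)$. If $a$ is in the relative interior of the face $F$, then $s_a$ vanishes on the colors not in $\Delta_F$ and on the $X_\sigma$ with $\sigma\notin\Sigma_F$. Let $X_F$ be the affine open set where $s_a\neq0$.

We use the following known facts.

\begin{itemize}
\item[(F1)] There is a closed $L_F$-stable subvariety $Z_F\subset X_F$ such that $Q_F^u\times Z_F\to X_F$ is an isomorphism (\cite{BLV86}). It is a smooth affine spherical $L_F$-variety, with weight lattice $\Z\Sigma$ and weight monoid $\Gamma_F$. Its spherical roots are the elements of $\Sigma$ with support in $\Phi_F$. It has the same set $S^p$ as $X$, and its colors are those of $X$ attached to the simple roots of $\Phi_F$, with the same pairing (see \cite{Ga15}).

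\item[(F2)] Let $G_c$ be a maximal compact subgroup of $G$ in which $T\cap G_c$ is a maximal torus. Let $m$ be the moment map of $\mathcal L$, with the sign for which the dominant part of $m(X)$ is $\mu(P)$. Two points with the same image under $m$ are conjugate under $G_c$. If $m(x)=\mu(a)$ with $a$ rational, then $s_a(x)\neq0$ (\cite{Bri87a}).

\item[(F3)] Let $Z$ be an affine spherical $L$-variety with weight lattice $\Xi$. Then $\Aut^L(Z)=\mathrm{Hom}(\Xi/\Xi',\C^*)$. Here $\Xi'$ is generated by the spherical roots of $Z$, after doubling the following ones: simple roots whose two colors have the same pairing with $\Xi$; roots of type $b(n)$, $n\geq2$, with short simple root in $S^p$; the root $2\alpha_1+\alpha_2$ of type $\mathsf G_2$; roots which are not in the root lattice (\cite{Kn96,Lo09a}).
\end{itemize}

\begin{lemma}\label{lem:aut}
For every face $F$, the group $\Aut^{L_F}(Z_F)$ is connected.
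\end{lemma}

\begin{proof}
If $\alpha\in\Sigma$ is a simple root in $\Phi_F$, then both its colors are in $\Delta_F$. Their pairings are linearly independent, because the $n_D$ are generic. The other kinds of doubled roots do not occur, since $\S$ is spherically closed and of adjoint type. So $\Xi'$ is generated by a subset of the basis $\Sigma$ of $\Xi$, and $\Xi/\Xi'$ is free.
\end{proof}

\subsection{Fixed points}

For $z\in X^T$ set $p(z)=m(z)$. It is the weight of the $T$-eigensections of $\mathcal L$ which do not vanish at $z$. If a $T$-stable curve joins $z$ to $z'$ and has tangent weight $\tau$ at $z$, then $p(z)-p(z')$ is a positive multiple of $\tau$. In particular $\langle\lambda,p\rangle$ decreases along descending curves.

\begin{lemma}\label{lem:fixed}
The map $z\mapsto(p(z),R(z),N(z))$ is a $W$-equivariant surjection from $X^T$ to the set of nodes. The fixed points with $p(z)$ dominant are the $T$-fixed points of the varieties $Z_v$, where $v$ is a vertex, and on $Z_v^T$ one has $p(z)=\mu(v)$.
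\end{lemma}

\begin{proof}
Let $p(z)$ be dominant. By (F2), $p(z)=\mu(a)$ and $z\in X_F$, where $a$ is in the relative interior of $F$. As $z$ is fixed by $T$, it lies in $Z_F$. If $F$ were not a vertex, $Z_F$ would carry an invertible $T$-eigenfunction of non-zero weight, which is impossible. Thus $F$ is a vertex $v$. Conversely, if $z\in Z_v^T$ then $s_v(z)\neq0$, so $p(z)=\mu(v)$.

Let $z\in Z_v^T$. The orbit $L_vz$ is closed in $Z_v$, because $z$ is fixed by a maximal torus. By Luna's slice theorem $Z_v\cong L_v\times^KV$, where $K$ is the stabilizer of $z$ and $V$ is the normal space to its orbit. So $(K,V)$ is a model. Every model arises in this way, since $Z_v$ is determined by $\Gamma_v$ (\cite{Lo09b}).

The boundary divisors through $z$ are the $X_\sigma$ with $\sigma\in\Sigma_v$. Indeed, these are the ones which meet $X_v$, and then they contain the closed orbit of $Z_v$. A $B$-eigenfunction of weight $-k\tau_{v,\sigma}$ has divisor $kX_\sigma$ on $X_v$. Hence $N(z)=N_v$. Finally, (F1) shows that $R(z)=R(K,V)$.
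\end{proof}

Notice that the set of roots of $K^\circ$ is $\Phi_v\setminus R(z)$.

\subsection{Subtori of codimension 1}\label{subsec:rank1}

Let $\tau$ be a non-zero weight and $T'=(\ker\tau)^\circ$. A component $Y$ of $X^{T'}$ is smooth, projective, and spherical under the centralizer of $T'$. If it is not a point, it is one of the following (\cite[\S7]{Bri97}).

\begin{itemize}
\item[(a)] The weight $\tau$ is not proportional to a root, and $Y$ is a $T$-stable projective line.
\end{itemize}
Otherwise $\tau$ is proportional to a root $\beta$, and $Y$ is acted on by the corresponding group $\SL_2$.
\begin{itemize}
\item[(b)] $Y$ is the flag variety of $\SL_2$.
\item[(c)] $Y$ is $\PP^1\times\PP^1$ with the diagonal action, or $\PP(S^2\C^2)$. There is one closed orbit. The open orbit contains two $T$-fixed points, exchanged by $s_\beta$, or one, respectively.
\item[(d)] $Y$ is a ruled surface with two closed orbits, which are sections. Each fiber is fixed pointwise by a maximal unipotent subgroup of $\SL_2$, and the open orbit contains no point fixed by a maximal torus.
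\end{itemize}
The remaining smooth projective spherical $\SL_2$-surface, $\PP(\C^2\oplus\C)$, does not occur. At its fixed point the tangent weights are $\pm\beta/2$, which are neither roots nor linearly independent.

In particular, at most two tangent weights at a fixed point are proportional to each other.

\begin{lemma}\label{lem:cong}\
\begin{enumerate}
\item If $z,z'\in Y^T$, then $R(z)$ and $R(z')$ are congruent modulo $\tau$.
\item Let $z\in X^T$ and $-\beta\notin R(z)$. If $\gamma\in R(z)$ and $\gamma+\beta\in\Phi$, then $\gamma+\beta\in R(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $T'$-weights of the tangent space of $X$ are constant along $Y$, and so are those of the normal lines to the boundary divisors containing $Y$. The other normal weights are trivial on $T'$. This gives (1). For (2), notice that the Lie algebra of the stabilizer of $z$ is stable under the root subgroup of $-\beta$.
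\end{proof}

\subsection{Rigidity}

Here we use that $\S$ is spherically closed.

\begin{lemma}\label{lem:rigid}
Let $z,z'\in X^T$ with $p(z)=p(z')$. Assume that $R(z)=R(z')$, or that $R(z)$ and $R(z')$ are congruent modulo some $\tau\in N(z)$. Then $z=z'$.
\end{lemma}

\begin{proof}
We can assume that $z,z'\in Z_v$. Set $L=L_v$ and write $Z_v=L\times^KV$, with $z=[1,0]$. Both points are in the closed orbit $L/K$, so $z'=nz$ for some $n\in N_L(T)$.

{\it Step 1: $R(z)=R(z')$.} Then $n$ preserves the roots of $K^\circ$, so it normalizes $K^\circ$. It preserves the weights of $V$ too. Hence there is a linear automorphism $\iota$ of $V$ with $\iota(ku)=n^{-1}kn\,\iota(u)$ for all $k\in K^\circ$ and $u\in V$. The formula
\[[l,u]\mapsto[ln,\iota(u)]\]
defines an $L$-automorphism of the finite cover $L\times^{K^\circ}V$ of $Z_v$.

This cover is spherical, so its group of $L$-automorphisms is commutative. Therefore our automorphism commutes with the deck transformations, and descends to an automorphism of $Z_v$ which sends $z$ to $z'$. By Lemma~\ref{lem:aut} the group $\Aut^L(Z_v)$ is connected, so it acts trivially on the finite set $Z_v^T$. Thus $z=z'$.

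{\it Step 2: congruence modulo a multiple $\tau$ of a root $\beta$.} Since $\tau$ is orthogonal to $\Phi_v$, we have $\beta\notin\Phi_v$, and we can take $\beta$ positive. Then $\beta$ is in $R(z)$ and in $R(z')$. At both points $\tau$ is a second tangent weight proportional to $\beta$, so $-\beta$ is in neither set. By Lemma~\ref{lem:cong}(2), both sets are determined by their number of elements in each $\beta$-string. Hence they are equal, and Step 1 applies.

{\it Step 3: congruence modulo $\tau=\tau_{v,\sigma}$, not proportional to a root.} Let $\gamma\in\Phi_v$. If $\gamma+k\tau$ is a root, with $k\neq0$, then its pairing with $\gamma^\vee$ is $2$, so $k\tau$ is a root. Therefore $\gamma$ is the only root in its class modulo $\Q\tau$. It follows that $R(z)\cap\Phi_v=R(z')\cap\Phi_v$, so $n$ normalizes $K^\circ$.

The scalars of $V$ act on $Z_v$ commuting with $L$, so they stabilize the smooth $L$-stable divisor $X_\sigma\cap Z_v$. Thus this divisor is $L\times^KV_0$, where $V=V_0\oplus\C_\tau$ as a $K$-module. Let $K_\tau$ be the kernel of the action of $K$ on $\C_\tau$. Let $e$ be the edge of $P$ through $v$ along which $a_\sigma$ becomes positive. Then $L_e=L$, and we can take
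\[Z_e=Z_v\setminus X_\sigma=L\times^{K_\tau}V_0 .\]

The group $K_\tau^\circ$ has maximal torus $T'=(\ker\tau)^\circ$ and the same roots as $K^\circ$, so it is normalized by $n$. By the congruence, $n$ preserves the $T'$-weights of $V_0$. As in Step 1, we obtain an $L$-automorphism of $Z_e$ which sends $[1,0]$ to $[n,0]$. By Lemma~\ref{lem:aut}, these two points lie in the same connected component of $Z_e^{T'}$. Projecting to $L/K$, we see that $z$ and $z'$ lie in the same connected component of $(L/K)^{T'}$.

Since $\tau$ is orthogonal to $\Phi_v$, the torus $T$ is generated by $T'$ and by the center of $L$, which acts trivially on $L/K$. Hence $(L/K)^{T'}=(L/K)^T$ is finite, and $z=z'$.
\end{proof}

By Lemmas \ref{lem:fixed} and \ref{lem:rigid}, we can identify $X^T$ with the set of nodes.

\subsection{Invariant curves}

\begin{lemma}\label{lem:follow}
Keep the notation of \ref{subsec:rank1}.
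\begin{enumerate}
\item Let $Y_0$ be the curve $Y$ in case (a), or a $T$-stable fiber of $Y$ in case (d). Let $y,y'$ be its fixed points and $\tau$ its tangent weight at $y$. Then $\tau\in N(y)$, $-\tau\in N(y')$, and $p(y')$ follows $p(y)$ in the direction $-\tau$.
\item In case (c), let $z$ be a fixed point of the open orbit with $\langle\beta^\vee,p(z)\rangle\geq0$. Let $y$ be the fixed point of the closed orbit with $\langle\beta^\vee,p(y)\rangle>0$. Then $p(y)$ follows $p(z)$ in the direction $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}\
\begin{enumerate}
\item The weights $\tau$ at $y$ and $-\tau$ at $y'$ are normal weights. In case (a) this is because they are not roots. In case (d) it is because exactly one of $\pm\beta$ moves each of the two points.

The points of $Y_0$ are fixed by $T'$, and in case (d) also by the root subgroup of $\beta$ or of $-\beta$. So their images under $m$ have no component along root spaces, and $m(Y_0)$ is the segment from $p(y)$ to $p(y')$.

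Assume that an interior point of this segment is $p(z)$, with $z\in X^T$. By (F2), some $x\in Y_0\setminus\{y,y'\}$ lies in $Gz$. Then the stabilizer of $x$ contains a maximal torus of $G$, which we can choose to contain $T'$. In case (a) this torus is $T$. In case (d) it gives a maximal torus of $\SL_2$ fixing a point of the open orbit. Both are impossible.

\item Apply the convexity of the moment polytope to $Y$ and to the centralizer of $T'$. Every interior point $q$ of the segment from $p(z)$ to $p(y)$ is the image of a point of $Y$. This point is not in the closed orbit, hence it is in $Gz$.

If $q=p(z')$ with $z'\in X^T$, then $z'\in Gz$ by (F2), so $z'\in Wz$. But for a $W$-invariant scalar product, the length of $p(z)+t\beta$ is strictly increasing for $t\geq0$. So $q$ is longer than $p(z)$, a contradiction.\qedhere
\end{enumerate}
\end{proof}

\begin{proposition}\label{prop:graph}
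Two nodes joined by an edge are joined by a $T$-stable curve. If a $T$-stable curve descends from $z$ to $z'$, then there is an oriented path from $z$ to $z'$.
\end{proposition}

\begin{proof}
Every $T$-stable curve lies in a component $Y$ as in \ref{subsec:rank1}. Let us identify the three kinds of edges.

{\it Edges (E1).} Exactly one of $\pm\beta$ lies in $R(z)$ if and only if the orbit of $z$ under the $\SL_2$ of $\beta$ is a projective line. This line joins $z$ to $s_\beta z$. So these edges correspond to the closed $\SL_2$-orbits in cases (b), (c) and (d).

{\it Edges (E2).} Both $\pm\beta$ lie in $R(z)$ if and only if $z$ is in the open orbit of a surface of type (c). Let $z$ and $y$ be as in Lemma~\ref{lem:follow}(2). By that lemma and by Lemma~\ref{lem:cong}, the node $y$ satisfies the conditions imposed on $x'$ in (E2). These conditions determine $p'$ and $R'$, so $y$ is the only such node. Thus the edges (E2) correspond to the $T$-stable lines through $z$, which end at $y$ and at $s_\beta y$.

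{\it Edges (E3).} By Lemmas \ref{lem:follow}(1) and \ref{lem:cong}, the two fixed points of a curve $Y_0$ satisfy (E3). Conversely, let $y$ and $y''$ satisfy (E3) with $\tau\in N(y)$, and let $Y$ be the component of $X^{T'}$ through $y$. It is not a point and it is not of type (b), since $\tau$ is a normal weight.

If $Y$ were of type (c), then $y$ would be in its closed orbit. By Lemma~\ref{lem:follow}(2), $y''$ would have the same position, hence the same normal weights, as a fixed point $z$ of the open orbit. But the only tangent weights at $z$ which are proportional to $\tau$ are the roots $\pm\beta\in R(z)$. This contradicts $-\tau\in N(y'')$.

So $Y$ is of type (a) or (d). Let $y'$ be the other fixed point of the curve $Y_0$ through $y$. Then $p(y')=p(y'')$, and $R(y')$ is congruent to $R(y'')$ modulo the normal weight $-\tau$. By Lemma~\ref{lem:rigid}, $y'=y''$. Thus the edges (E3) correspond to the curves $Y_0$.

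There remain the other $T$-stable curves in the surfaces of types (c) and (d). In type (c) they join $y$ to $s_\beta y$, as the closed orbit does. In type (d) they join the highest of the four fixed points to the lowest, and these two points are also joined by an oriented path made of a section and a fiber.
\end{proof}

\subsection{End of the proofs}\label{subsec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Identify the nodes with $X^T$. By \ref{subsec:cells}, the map $x\mapsto O_x=C(x)\cap G/H$ is a bijection from the positive nodes to the $B$-orbits of $G/H$. By Proposition~\ref{prop:graph}, $\mathcal F(x)$ is the set of points reached from $x$ by descending curves. So (1) is Theorem~\ref{thm:cells}, and (3) is Corollary~\ref{cor:weak}.

The dimension of $O_x$ is the number of tangent weights at $x$ which are positive on $\lambda$. Moreover, $O_x$ is the complement in the affine space $C(x)$ of its intersections with the boundary divisors through $x$. These are smooth irreducible $B$-stable hypersurfaces, whose equations have weights $-\tau$, $\tau\in N$. A $B$-eigenfunction on $O_x$ is invertible, hence it is a monomial in these equations, up to a scalar. This gives (2).
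\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:levi}]\
\begin{enumerate}
\item Let $(K,V)$ be a model at $v$, and set $L=L_v$. The variety $Z_v$ has exactly $\card\Sigma$ prime divisors stable under $B\cap L$, and their valuations are linearly independent. Hence $\mathrm{Pic}\,Z_v=\mathrm{Pic}(L/K)$ is finite. This means that every character of $K$ has a multiple which extends to $L$.

If $H$ lies in a Borel subgroup, then $X$ maps to $G/B$, being toroidal. So $K$ lies in a Borel subgroup and $K=T$. By the above, $L=T$.

Let $\Phi$ be simply laced, and assume $K\neq L$. The group $K$ is reductive and spherical, of maximal rank. By the classification of such subgroups (\cite{Kr79,Bri87b}, and the tables in \cite{BP15}), $K^\circ$ is symmetric, and the condition on characters forces $L/K$ to have a color of type $2a$, attached to some simple root $\alpha$. The map $Z_v\to L/K$ has connected fibers, so $\alpha$ has a color of the same type in $Z_v$. Hence $2\alpha\in\Sigma$.

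\item Here $v$ has a model if and only if $Z_v$ has a point fixed by $L_v$. By the theory of spherical embeddings (\cite{Kn91}), this happens if and only if the interior of the cone dual to $\Gamma_v$ meets the valuation cone of $Z_v$. By (F1) and by duality of cones, this is the stated condition. The fixed point is then the only $T$-fixed point of $Z_v$.

\item Let $\tau$ be a normal weight at a node $y$, and let $Y$ be the component of $X^{T'}$ through $y$. In cases (a) and (d), the next position in the direction $-\tau$ is the other end of $Y_0$, and it has the same number of normal weights as $y$. In case (c) it is a fixed point of the open orbit of $Y$, and it has one normal weight fewer. Therefore $\beta$ is singular for a node $z$ if and only if $\pm\beta\in R(z)$. Furthermore, neither of $\pm\beta$ is in $R(z)$ if and only if $\langle\beta^\vee,p(z)\rangle=0$. The rule now follows from the description of the edges in the proof of Proposition~\ref{prop:graph}.\qedhere
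\end{enumerate}
\end{proof}

\end{document}
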